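\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\cp}{\mathsf{cap}}
\newcommand{\PDP}{\textsc{Planar Disjoint Paths}}

\title{Planar Disjoint Paths Needs Exponential Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\PDP{} asks whether $k$ given pairs of vertices of an undirected planar $n$-vertex graph can be joined by vertex-disjoint paths. The problem has a kernel of size $2^{\Oh(k)}$, and [W{\l}odarczyk, Zehavi, FOCS'23] ruled out a polynomial kernel unless coNP $\subseteq$ NP/poly. We show that the exponential size is optimal, under a stronger assumption of the same kind. A kernel of size $2^{o(k)}$ would give nondeterministic circuits of size $2^{\Oh(\sqrt{\mu})}$ for refuting 3-CNF formulas with $\mu$ clauses, and of size $f(q)\cdot n^{\Oh(1)}$ for refuting $q$-cliques. The same holds for treewidth reduction to $2^{o(k)}$.

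We also obtain lower bounds on the running time. There is no $2^{\Oh(k)}n^{\Oh(1)}$-time algorithm unless FPT $=$ W[1]. Moreover, 3-SAT with $\mu$ clauses reduces in time $2^{\Oh(\sqrt\mu)}$ to an instance with only $\Oh(\sqrt{\mu})$ pairs. So improving the known running time $2^{\Oh(k^2)}n$ to $2^{o(k^2)}n^{\Oh(1)}$, or Schrijver's $n^{\Oh(k)}$ to $n^{o(k)}$, would solve 3-SAT in subexponential time. The reductions produce subcubic graphs and apply to edge-disjoint paths too.
\end{abstract}

\section{Introduction}

An instance of \textsc{Disjoint Paths} consists of an undirected graph on $n$ vertices and $k$ pairs of terminals, which are to be connected by pairwise vertex-disjoint paths. Robertson and Seymour~\cite{GM13} proved that the problem is fixed-parameter tractable in $k$. Its restriction to planar graphs, \PDP, is NP-hard~\cite{KvL} and is the main test case for making their theory efficient.

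Schrijver~\cite{Sch} solved \PDP{} in time $n^{\Oh(k)}$. Adler et al.~\cite{AKKLST} showed that the treewidth $\tw$ of the input can be reduced to $2^{\Oh(k)}$. Building on both results, Lokshtanov et al.~\cite{LMPSZ} obtained the running time $2^{\Oh(k^2)}n^{\Oh(1)}$, which Cho, Oh, and Oh~\cite{COO} improved to $2^{\Oh(k^2)}n$. W{\l}odarczyk and Zehavi~\cite{WZ} gave a kernel with $\Oh(k^{12}\tw^{12})$ vertices, which after treewidth reduction has size $2^{\Oh(k)}$. Recently, Cho, Oh, and Wiederrecht~\cite{COW} extended these results to surfaces of Euler genus $g$, with running time $2^{\Oh(k^2+g^2)}n$ and kernel size $2^{\Oh(k+g)}$.

\paragraph{1.1. Our focus: Matching lower bounds.}
The known lower bounds are far from these upper bounds. The first main theorem of~\cite{WZ} excludes kernels of size $k^{\Oh(1)}$ unless coNP $\subseteq$ NP/poly. It is proved by encoding \textsc{Set Cover} on a universe of size $u$ with $\Oh(u^7)$ terminal pairs. Since \textsc{Set Cover} has a trivial kernel of size $2^{\Oh(u)}$, that estimate cannot yield more than $2^{\Omega(k^{1/7})}$ under any assumption. For the running time, the only lower bound in terms of $k$ that we know of excludes $2^{o(\sqrt k)}n^{\Oh(1)}$ under the Exponential Time Hypothesis (ETH). Whether time $2^{o(k^2)}n^{\Oh(1)}$, or even $2^{\Oh(k)}n^{\Oh(1)}$, can be achieved is asked in~\cite[Section~6]{WZ}.

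\paragraph{1.2. Kernel size: Our first main theorem.}
A \emph{compression} of size $f(k)$ is a polynomial-time many-one reduction, to an arbitrary language, whose output has at most $f(k)$ bits. Every kernel is a compression. Consider the following two statements.
\begin{itemize}[leftmargin=3em]
\item[(S)] The unsatisfiable 3-CNF formulas with $\mu$ clauses are recognized by nondeterministic circuits of size $2^{\Oh(\sqrt\mu)}$.
\item[(C)] The $n$-vertex graphs without a $q$-clique are recognized by nondeterministic circuits of size $2^{\Oh(q^2)}n^{\Oh(1)}$, where the exponent of $n$ does not depend on $q$.
\end{itemize}
They are a subexponential and a parameterized version of the collapse coNP $\subseteq$ NP/poly.

\begin{theorem}[{\bf Main Theorem I}]\label{thm:kernel}
There is $\varepsilon>0$ such that \PDP{} has no compression of size $\Oh(2^{\varepsilon k})$, unless both \textup{(S)} and \textup{(C)} hold.
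\end{theorem}

Thus, if either statement fails, the optimal kernel size is $2^{\Theta(k)}$. This assumption is stronger than coNP $\not\subseteq$ NP/poly. Under the weaker one our reduction recovers the theorem of~\cite{WZ} (Corollary~\ref{cor:setcover}).

\paragraph{1.3. Running time: Our second main theorem.}
The next theorem gives conditional negative answers to both parts of the question from~\cite{WZ}.

\begin{theorem}[{\bf Main Theorem II}]\label{thm:time}
\leavevmode
\begin{enumerate}[(a),nosep]
\item \PDP{} cannot be solved in time $2^{\Oh(k)}n^{\Oh(1)}$ unless \textup{FPT} $=$ \textup{W[1]}.
\item A 3-CNF formula with $\mu$ clauses can be transformed in time $2^{\Oh(\sqrt\mu)}$ into an equivalent instance of \PDP{} with $k=\Oh(\sqrt\mu)$.
\end{enumerate}
\end{theorem}

By (b), a $2^{o(k^2)}n^{o(k)}$-time algorithm would solve 3-SAT in time $2^{o(\mu)}$. So under ETH~\cite{IPZ} the exponents in~\cite{COO,LMPSZ,Sch} are all optimal up to constant factors.\footnote{The bibliography of~\cite{MinSum} lists a work whose title announces that ETH is false. We have not seen that work. None of our theorems assumes ETH; only this reading of Theorem~\ref{thm:time}(b) does.} Weaker assumptions give correspondingly weaker bounds: for $1\le\alpha<2$, time $2^{\Oh(k^\alpha)}n^{\Oh(1)}$ would solve 3-SAT in time $2^{\Oh(\mu^{\alpha/2})}$.

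\paragraph{1.4. Implication for treewidth reductions.}
Adler and Krause~\cite{AK} showed that deleting irrelevant vertices cannot bring the treewidth down to $2^{o(k)}$. For arbitrary polynomial-time methods, treewidth $k^{\Oh(1)}$ was excluded in~\cite{WZ}. As in that paper, we can compose a hypothetical treewidth reduction with the kernel on $\Oh(k^{12}\tw^{12})$ vertices. Theorem~\ref{thm:kernel} then shows that the exponent in~\cite{AKKLST} is optimal up to a constant factor, whatever the method.

\begin{corollary}
There is $\delta>0$ such that, unless both \textup{(S)} and \textup{(C)} hold, no polynomial-time algorithm transforms every instance of \PDP{} into an equivalent one whose treewidth and number of pairs are $\Oh(2^{\delta k})$.
\end{corollary}

\paragraph{1.5. The reduction behind the theorems.}
Write $x[j]$ for the $j$-th binary digit of $x$, so that $x=\sum_{j\ge1}2^{j-1}x[j]$. A \emph{table system} of \emph{width} $w\ge1$ has variables ranging over $\{0,\dots,2^w-1\}$ and the following constraints.
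\begin{itemize}[nosep]
\item There are $m\ge1$ \emph{tables}. Each names three variables, not necessarily distinct, and lists their allowed triples of values.
\item There is at most one \emph{transposition}. It names variables $r_1,\dots,r_w,c_1,\dots,c_w$ and requires $c_j[i]=r_i[j]$ for all $i,j$.
\end{itemize}

\begin{theorem}\label{thm:reduction}
A table system of width $w$ with $m$ tables can be transformed in time $(m2^w)^{\Oh(1)}$ into an equivalent instance of \PDP{} with $\Oh(m+w)$ pairs. The graph is subcubic and the terminals are distinct vertices of degree one.
\end{theorem}

The point is that the number of pairs is additive in $m$ and $w$, although a solution may carry $\Theta(mw)$ bits. On the instances produced, edge-disjoint paths are vertex-disjoint. Hence Theorems~\ref{thm:kernel} and~\ref{thm:time} hold for \textsc{Planar Edge-Disjoint Paths} as well.

\paragraph{1.6. Organization.}
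Section~\ref{sec:outline} explains the ideas and their origins, and Section~\ref{sec:prelims} sets up the routing model. Section~\ref{sec:gadgets} constructs two gadgets. Section~\ref{sec:hardness} assembles them and proves the theorems. Section~\ref{sec:conclusion} lists open questions.

\section{Outline}\label{sec:outline}

Following~\cite{WZ}, we first work with plane graphs that have large edge capacities and large demands. The subset gadget there spends separate terminals on each bit of a choice, and each large demand is implemented with terminals of its own. We can afford only $\Oh(1)$ terminals per table, so everything that costs $\Theta(w)$ terminals has to be shared by all tables.

\paragraph{Variables as demands.}
The doubling construction of Adler and Krause~\cite{AK}, used in~\cite{WZ} to implement weights, produces $N$ parallel strands from $\Oh(\log N)$ pairs. We produce one such bundle and represent a variable by one more path running inside it. The position of that path in the bundle is the value of the variable. If the path in position $x$ is sent on a detour, it drags along the $x-1$ strands above it. In this way $\Oh(1)$ terminals create a request whose demand is a variable, and linear equations between variables become easy to express.

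\paragraph{Convex constraints.}
Let a bundle cross a sequence of concentric rings. In each ring, the strands that do not fit through a direct edge must go around the ring, which twists the bundle. The least possible total twist is a convex function of the thickness of the bundle. This expresses an inequality $\eta\ge\psi(\xi)$, for any nondecreasing convex $\psi$, with two requests.

\paragraph{Reading bits.}
Convex constraints cannot express arbitrary tables. For the missing ingredient we use the doubling construction again, now with thick paths. The space between them is a long tube that passes exponentially many times through one corridor. We send a \emph{probe} of thickness $g$ along the tube to a prescribed position $\xi$ across the corridor. The number of times it goes around the $j$-th bend is a linear function of the \emph{bits} of $\xi$. Many probes can share the tube, and their loads add up. So $\Oh(m+b)$ requests compute all the numbers
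\[
z_j=\sum_{i=1}^m g_i\cdot\xi_i[j]\qquad(j=1,\dots,b).
\]

\paragraph{Tables and transposition.}
For $g_i=2^i$ this formula transposes a bit matrix. For $g_i=\xi_i$ it gives $\sum_j2^{j-1}z_j=\sum_i\xi_i^2$. For every set $S_i$, the function $\xi^2+1_{[\xi\notin S_i]}$ is convex on the integers. We can therefore require
\[
\eta_i\ge \xi_i^2+1_{[\xi_i\notin S_i]}\ \text{ for all }i,\qquad \sum_i\eta_i=\sum_i\xi_i^2 .
\]
These conditions force $\xi_i\in S_i$ for every $i$. Thus a single non-convex equation checks all tables.

\section{Preliminaries}\label{sec:prelims}

We write $[a,b]$ for an interval of integers, $[b]=[1,b]$, and $x^+=\max(x,0)$. A \emph{cross-cut} of a closed disc is a simple arc in it that meets the boundary exactly in its two ends.

\paragraph{Curves.}
Let $G$ be a connected plane multigraph, possibly with loops, with positive integer capacities $\cp(e)$. Thicken its vertices to discs and its edges to bands, obtaining a surface $\Sigma$. The components of $\mathbb R^2\setminus\Sigma$ are the \emph{faces}. Adding the bounded faces to $\Sigma$ gives a closed disc $\Delta$. The \emph{gate} of an edge $e$, also denoted by $e$, is a fixed segment across its band. Cutting $\Sigma$ along all gates leaves one disc for each vertex, called its \emph{room}. The boundary of a room alternates between copies of gates and pieces of $\partial\Sigma$, called \emph{corners}.

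A \emph{curve} is a simple polygonal arc that has its ends in corners, otherwise runs in the interior of $\Sigma$, and crosses gates transversally. A family of curves is \emph{feasible} if the curves are pairwise disjoint and together cross each gate $e$ at most $\cp(e)$ times.

\begin{definition}[Network]\label{def:network}
A \emph{network} is such a graph $G$ with a list of \emph{requests} $(s_i,F_i)$. The \emph{ports} $s_i$ are disjoint segments in corners on the outer face. The \emph{targets} $F_i$ are distinct bounded faces, and each is joined by some gate to the outer face or to another target.

A curve with both ends in $s_i$, together with the part of $s_i$ between them (its \emph{base}), bounds a disc (its \emph{inside}). The curve is a \emph{lasso} of request $i$ if its inside contains $F_i$. Demands $d_i\ge1$ are \emph{routable} if there is a feasible family consisting of $d_i$ lassos of request $i$ for each $i$.
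\end{definition}

The following facts are immediate from the Jordan curve theorem.

\begin{observation}\label{obs:lasso}
\leavevmode
\begin{enumerate}[(a),nosep]
\item In a routing, lassos of the same request are nested and lassos of different requests have disjoint insides. So a lasso crosses every gate that joins its target to the outer face or to another target.
\item If a disc contains a lasso and its base, and a cross-cut of that disc separates the base from the target, then the lasso meets the cross-cut at least twice.
\end{enumerate}
\end{observation}

\paragraph{Threads.}
A \emph{pin} is an end of a gate together with a direction of crossing that gate. In a feasible family, an oriented curve \emph{passes} the pin if the crossing nearest to that end belongs to this curve and has the given direction. A \emph{thread} consists of a start and an end, both points in corners, and a sequence of pins. A \emph{thread instance} is a graph $G$ as above with a set of threads, in which all starts, ends, and pinned gate ends are distinct. A solution is a feasible family with one curve per thread, going from its start to its end and passing its pins in order. Distinct pins must be passed at distinct points.

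The next lemma is a variant of the replacement of vertices by walls in~\cite[Section~5.6]{WZ}.

\begin{lemma}\label{lem:threads}
A thread instance with $t$ threads and $p$ pins can be transformed, in time polynomial in $t+\sum_e\cp(e)$, into an equivalent instance of \PDP{} with $t+p$ pairs. The graph is subcubic and the terminals are distinct vertices of degree one.
\end{lemma}
\begin{proof}
If a gate has more pins than capacity, the answer is no. Otherwise put $\cp(e)$ vertices on each gate $e$, and a vertex at each start and end. In a room with $q$ vertices on its boundary, draw a $q\times q$ grid and join these vertices, in cyclic order, to its top row. For each pin, split the gate vertex nearest to the pinned end into two vertices of degree one, one on each side. A thread with $j$ pins now gives $j+1$ terminal pairs: from the start to the entry side of the first pin, from the exit side of that pin to the entry side of the next, and so on. Finally, split each vertex of degree four into two adjacent vertices of degree three, preserving planarity.

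The graph is drawn in $\Sigma$, so disjoint paths concatenate to a solution of the thread instance. Conversely, given a solution, assign the crossings of each gate to its vertices in order, with pinned crossings assigned to the split vertices. In each room we must then realize a non-crossing matching. Join positions $a<b$ by going down column $a$ to row $b-a$, along that row, and up column $b$. These paths are disjoint, and they survive the final splitting.
\end{proof}

\section{Two gadgets}\label{sec:gadgets}

\subsection{Convexity gadget}

The analysis of this gadget uses winding numbers on a cylinder, as in~\cite{GM6}, and crossing words in a free group, as in~\cite{Sch}.

\begin{proposition}\label{prop:convex}
Let $a_1,\dots,a_\nu,\omega$ be positive integers. One can construct a network with two requests, $2\nu+1$ edges, and capacities at most $\omega+2\max_r a_r$, with the following property. Whenever $x>\nu\omega$, $y\ge1$, and $x+y\le\omega+\min_r a_r$, the demands $(x,y)$ are routable if and only if
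\begin{equation}\label{eq:convex}
y+2\sum_{r=1}^\nu(x+y-a_r)^+\le\nu\omega .
\end{equation}
\end{proposition}
\begin{proof}
Take a horizontal cylinder whose left end lies in the outer face and whose right end lies in a face $I$. Place $v_0,\dots,v_\nu$ from left to right on a line. For $r\in[\nu]$, join $v_{r-1}$ to $v_r$ by two edges. The edge $e_r$ is straight and has capacity $2a_r+\omega$. The edge $f_r$ leaves $v_{r-1}$ upwards, goes once around the cylinder, enters $v_r$ from below, and has capacity $\omega$. To the right of $v_\nu$ attach a loop $\lambda$ of capacity $a_1+\omega$, which separates a new face $F$ from $I$. Put two ports on the left of $v_0$, with $s_1$ above $s_2$. The requests are $(s_1,F)$ and $(s_2,I)$.

Let $\rho$ be an arc from the outer face to $I$ consisting of the gates $f_1,\dots,f_\nu$ and arcs in the faces between them. The \emph{winding} of an oriented curve is its signed number of crossings with $\rho$, where traversing $f_r$ towards $v_r$ counts as $+1$. Set $M=2(x+y)$ and
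\[
\varphi_r^{\min}=\max(M-\cp(e_r),\,-\omega)=2(x+y-a_r)^+-\omega .
\]
Then \eqref{eq:convex} says that $\sum_r\varphi^{\min}_r\le-y$.

\medskip\noindent\emph{Necessity.}
Orient each lasso of a routing from its upper end to its lower end. The arcs $\lambda$ and $\rho$ cut $\Delta\setminus(F\cup I)$ into a disc. So the homotopy class of a lasso $L$, based at the boundary segment containing both ports, is given by its reduced crossing word $\langle L\rangle$ in the free group on the letters $\lambda,\rho$.

Let $L_1,L_2$ be any lassos of the first and second request. The part of $\Delta$ outside both contains neither $F$ nor $I$. Hence their product is homotopic to the boundary of $\Delta$, that is, $\langle L_1\rangle\langle L_2\rangle=\rho$. In particular, all lassos of the first request have the same word. As $x>\nu\omega$, one of them avoids $\rho$. It separates $F$ from $I$, so its word is $\lambda^{\pm1}$. All lassos of the second request therefore have the word $\lambda^{\mp1}\rho$.

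Split each lasso at a crossing with $\lambda$ that survives the reduction of its word, and orient both halves away from the port. We get $M$ arcs, of which $y$ have winding $-1$ and the others winding $0$. Let $\varphi_r$ be their total signed number of crossings with $f_r$, so $\sum_r\varphi_r=-y$. Each arc crosses the cut $\{e_r,f_r\}$ net once. Thus $M-\varphi_r\le\cp(e_r)$, and also $\varphi_r\ge-\omega$. So $\varphi_r\ge\varphi_r^{\min}$, and \eqref{eq:convex} follows.

\medskip\noindent\emph{Sufficiency.}
By assumption $\varphi_r^{\min}\le\omega$. So we can choose integers $\varphi_r\in[\varphi_r^{\min},\omega]$ with sum $-y$. Mark $M-\varphi_r>0$ rightward crossings on $e_r$, and $|\varphi_r|$ crossings on $f_r$ directed according to the sign of $\varphi_r$. Mark $2x$ starting points on $s_1$ and $2y$ on $s_2$. Mark $x+y$ points on $\lambda$; their $M$ copies in the room of $v_\nu$ are the ending points. All capacities are respected.

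The cyclic order at $v_r$ is $e_r,f_{r+1},e_{r+1},f_r$, where the ports play the role of $e_0$, the copies of $\lambda$ play the role of $e_{\nu+1}$, and $f_0,f_{\nu+1}$ are absent. So in each room the entering points are consecutive, and there are as many of them as leaving points. Join them by parallel arcs. This produces $M$ disjoint arcs from starting to ending points, and possibly some closed curves. The closed curves avoid these arcs, so they have winding $0$. We discard them.

Number the starting points and the ending points by $[M]$ from the top. In the universal cover of the cylinder the arcs define an order-preserving bijection of $\mathbb Z$, that is, a shift by some $\delta$. Arc $t$ has winding $-\lfloor(t+\delta-1)/M\rfloor$, and these numbers sum to $-\delta$. Hence $\delta=y$.

The loop $\lambda$ joins ending point $t$ to ending point $M+1-t$. So the $2x$ arcs from $s_1$ pair up into $x$ curves that have winding $0$ and cross $\lambda$ once. These enclose $F$. The arcs from $s_2$ pair up into $y$ curves of winding $\pm1$. These enclose $I$.
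\end{proof}

\subsection{Folds}

We need a version of the construction of Adler and Krause~\cite{AK} that tolerates spare capacity.

\begin{definition}[Fold]
Let $h\ge2$ and let $Q$ be a connected plane multigraph. The \emph{fold of height $h$ around $Q$} consists of vertices $J_0,\dots,J_{h-1}$, the graph $Q$, and a vertex $J_h$, placed from left to right and joined consecutively by bridges $e_1,\dots,e_{h+1}$. For $j\in[h]$, a loop $\ell_j$ hangs below $J_j$ and bounds a face $F_j$, and a port $s_j$ lies on the lower side of $J_{j-1}$. For $0<j<h$, the counterclockwise order at $J_j$ is $e_j,s_{j+1},\ell_j,\ell_j,e_{j+1}$. The \emph{fold requests} are $(s_j,F_j)$ for $j\in[h]$. The \emph{fold gates} are the $2h+1$ gates $e_j,\ell_j$.
\end{definition}

\begin{figure}[t]
\centering
\begin{tikzpicture}[v/.style={circle,fill,inner sep=1.6pt},font=\small]
\foreach \x/\n in {0/J_0,2/J_1,4/J_2,6/q_0,8.4/q_1,10.8/q_2,12.8/J_3}
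  {\node[v] at (\x,0) {}; \node at (\x,0.5) {$\n$};}
\draw (0,0)--(6,0) (10.8,0)--(12.8,0);
\foreach \x/\j in {1/1,3/2,5/3,11.8/4} {\node at (\x,0.2) {$e_\j$};}
\foreach \x/\j in {2/1,4/2,12.8/3}
  {\draw (\x,0) .. controls (\x-0.9,-1.7) and (\x+1.4,-1.7) .. (\x,0);
   \node at (\x+0.15,-0.9) {$F_\j$}; \node at (\x+0.25,-1.55) {$\ell_\j$};}
\foreach \x/\j in {0/1,2/2,4/3}
  {\draw[densely dashed] (\x,0)--(\x-0.55,-0.45); \node at (\x-0.75,-0.6) {$s_\j$};}
\foreach \x/\i in {6/1,8.4/2}
  {\foreach \y in {1.3,0.45,-0.45,-1.3}
     {\draw (\x,0) .. controls (\x+0.7,\y) and (\x+1.7,\y) .. (\x+2.4,0);}
   \node at (\x+1.2,0.65) {$U_\i$}; \node at (\x+1.2,0) {$X_\i$};
   \node at (\x+1.2,-0.65) {$U'_\i$};}
\end{tikzpicture}
\caption{A fold of height $3$ around the graph $Q$ of Proposition~\ref{prop:bits} with $m=2$. Dashed lines indicate the ports of the fold requests.}\label{fig:fold}
\end{figure}

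See Figure~\ref{fig:fold}. Put $w_j=2^j-1$, and let $\Delta_Q$ be the part of $\Delta$ between the gates $e_h$ and $e_{h+1}$.

\paragraph{The standard picture.}
We draw disjoint arcs in $\Delta$, called \emph{cores}, ignoring the faces of $Q$. Core $1$ goes from $s_1$ through $e_1$ to $F_1$. Suppose cores $1,\dots,j$ have been drawn, $j<h$, and they have $w_j$ arcs in the room of $J_j$, each from $e_j$ to $\ell_j$ or $F_j$. These arcs separate $s_{j+1}$ from $e_{j+1}$. Push them all through $e_{j+1}$ and around $F_{j+1}$. Then draw core $j+1$ from $s_{j+1}$ to $F_{j+1}$ in the middle of the resulting finger.

The \emph{standard lasso} $i$ is the boundary of a thin neighborhood of core $i$ and $F_i$. For $i\le j\le h$, it crosses $e_j$ exactly $2^{j-i+1}$ times and $\ell_j$ exactly $2^{j-i}$ times. It crosses $e_{h+1}$ as often as $e_h$, and it crosses no other fold gate. We call these the \emph{standard counts}. Summed over $i$, they give the \emph{standard loads}: $2w_j$ on $e_j$ and $w_j$ on $\ell_j$ for $j\in[h]$, and $2w_h$ on $e_{h+1}$. A lasso of a fold request is \emph{exact} if it has the standard counts on all fold gates.

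\begin{lemma}\label{lem:doubling}
Let $E\ge0$, $\sigma=(2h+1)E$, and $\Lambda>\sigma$. Consider disjoint lassos, at least $\Lambda$ for each fold request, that cross every fold gate at most $\Lambda\cdot(\text{standard load})+E$ times.
\begin{enumerate}[(a),nosep]
\item Every lasso has at least the standard counts, and at most $\sigma$ lassos are not exact.
\item Any choice of one exact lasso per fold request is mapped to the standard lassos by a homeomorphism of $\Delta$ that preserves the fold gates with their ends, the ports $s_j$, and the faces $F_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{$j$-excursion} is a subarc of a lasso that has both ends on $e_j$, otherwise lies to the right of $e_j$, and crosses $\ell_j$. Its \emph{halves} are its part up to the first crossing with $\ell_j$ and its part from the last such crossing. We show by induction on $j$ that every lasso of a request $i\le j$ contains $2^{j-i}$ disjoint $j$-excursions. For $i=j$ this holds because the lasso starts to the left of $e_j$ and must cross $\ell_j$.

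Assume the claim for some $j<h$. The requests $1,\dots,j$ then cross $e_j$ at least $2w_j\Lambda$ times and $\ell_j$ at least $w_j\Lambda$ times. Since $\Lambda>2E$, some lasso of request $j+1$ avoids both gates. Follow it from $s_{j+1}$ to its first crossing with $\ell_{j+1}$, and continue along that gate to the outer face. This gives a cross-cut $\gamma$ of $\Delta$ disjoint from $e_j$ and $\ell_j$.

Along the lower boundary of $\Delta$ we meet $e_j,s_{j+1},\ell_j,\ell_{j+1}$ in this order. So $\gamma$ separates $e_j$ from $\ell_j$. Each half of a $j$-excursion of a request $i\le j$ must meet $\gamma$, and it can do so only on $\ell_{j+1}$. Both its ends are to the left of $e_{j+1}$, so it contains a $(j+1)$-excursion. This completes the induction.

Each half of an $h$-excursion also crosses $e_{h+1}$. Hence all counts are at least the standard ones. Their total excess is at most $E$ on each fold gate, which proves (a).

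For exact lassos, the crossings just exhibited are the only ones. So for $j<h$, a half of a $j$-excursion, read from $e_j$ to $\ell_j$, begins with an arc from $e_j$ to $e_{j+1}$ and ends with an arc from $e_{j+1}$ to $\ell_j$. Both arcs lie in the room of $J_j$. The ends of lasso $j+1$ are also joined directly to $e_{j+1}$. Thus, for $0\le j<h$, each arc in the room of $J_j$ has exactly one end on $e_{j+1}$. Likewise, each arc in $\Delta_Q$ or in the room of $J_h$ has exactly one end on $e_{h+1}$. In each of these discs there is only one such non-crossing matching. This gives (b).
\end{proof}

The part of $\Delta$ outside the standard lassos is a disc, which we call the \emph{tube}. The segments of fold gates in the tube are the \emph{lanes}, and they cut the tube into \emph{cells}. For $j\in[h]$, number the lanes of $e_j$ by $0,\dots,w_j$ from the top. Number the cells in $\Delta_Q$ by $0,\dots,w_h$ in the same way. Two consecutive cells of $\Delta_Q$ are separated by a \emph{layer}, a strip of the inside of one lasso. Define
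\[
n_j(\xi)=\xi[j]+\sum_{t<j}2^{j-1-t}\,\xi[t].
\]

\begin{lemma}\label{lem:tube}
The cells form a path that starts with the cell to the left of lane $0$ of $e_1$. For $0\le\xi<2^{h-1}$ and $j<h$, exactly $n_j(\xi)$ lanes of $\ell_j$ precede cell $2\xi$ of $\Delta_Q$ on this path.
\end{lemma}
\begin{proof}
Let $0<j<h$ and $a\in[0,w_j]$. In the room of $J_j$, lane $a$ of $e_j$ continues as lane $a$ of $e_{j+1}$. The lanes $w_{j+1}-a$ and $2^j+a$ of $e_{j+1}$ are connected through a lane of $\ell_j$. At the right end, cells $a$ and $w_h-a$ of $\Delta_Q$ are connected through a lane of $\ell_h$.

By downward induction on $j$, the tube entering through lane $a$ of $e_j$ returns through lane $w_j-a$. Indeed, it enters lane $a$ of $e_{j+1}$, returns through lane $w_{j+1}-a$, and passes $\ell_j$. It then enters lane $2^j+a$ of $e_{j+1}$ and returns through lane $w_{j+1}-2^j-a=w_j-a$.

Starting from lane $0$ of $e_1$, the tube therefore enters $e_j$ through the lanes $\sum_{1\le t<j}2^tb_t$, in the lexicographic order of $(b_1,\dots,b_{j-1})\in\{0,1\}^{j-1}$, and it visits every lane. When it reaches cell $2\xi$ of $\Delta_Q$, it has completed $\sum_{t<j}2^{j-1-t}\xi[t]$ trips beyond $e_j$. Each of them passed $\ell_j$ once. The current trip has already passed $\ell_j$ exactly when $\xi[j]=1$.
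\end{proof}

\subsection{Bit gadget}

\begin{proposition}\label{prop:bits}
Let $b,m,Y$ be positive integers, $h=b+1$, $E=2^{h+3}Y$, and $\sigma=(2h+1)E$. Fix integers $\Lambda\ge2^{h+1}\sigma$, $B_1,\dots,B_b\in[0,E]$, and $P_i,P'_i\ge2^{h+2}\Lambda$ for $i\in[m]$. One can construct a network with $h$ fold requests, $m$ \emph{probes}, $m$ \emph{upper readers}, and $m$ \emph{lower readers}, with $\Oh(b+m)$ edges and capacities $\Oh(\max_i(P_i+P_i'))$, that has the following property. Suppose that
\begin{itemize}[nosep]
\item fold request $j$ has demand $\Lambda+y_j$, where $y_j\in[0,Y]$;
\item probe $i$ has demand $g_i\ge1$, where $\sum_ig_i\le Y$;
\item upper reader $i$ has demand $P_i-4\Lambda\xi_i$ and lower reader $i$ has demand $P'_i-2\Lambda(w_h-2\xi_i)$, where $\xi_i\in[0,2^b-1]$.
\end{itemize}
Then the demands are routable if and only if
\begin{equation}\label{eq:bits}
\sum_{t\le j}2^{j-t}y_t+2\sum_{i=1}^m g_i\,n_j(\xi_i)\le B_j\qquad\text{for all }j\in[b].
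\end{equation}
\end{proposition}
\begin{proof}
Let $Q$ have vertices $q_0,\dots,q_m$ from left to right. Join $q_{i-1}$ to $q_i$ by four parallel edges, called \emph{slot} $i$. From top to bottom they have capacities $P_i$, $P_i+E$, $P'_i+E$, $P'_i$, and the faces between them are $U_i,X_i,U'_i$. Take the fold of height $h$ around $Q$, attached at $q_0$ and $q_m$. For $j\le b$, the gate $\ell_j$ has capacity $w_j\Lambda+B_j$. Every other fold gate has capacity $\Lambda\cdot(\text{standard load})+E$.

Probe $i$ has target $X_i$ and a port on the upper side of $J_0$. Upper reader $i$ has target $U_i$ and a port on the upper side of $q_{i-1}$. Lower reader $i$ has target $U_i'$ and a port on the lower side of $q_{i-1}$. Every reader has demand at least $\Lambda$.

\medskip\noindent\emph{Sufficiency.}
Draw the cores of the standard picture. In slot $i$, let the top $2\xi_i$ of their $w_h$ arcs use the second edge and the others the third. Then $X_i$ lies in cell $2\xi_i$. Route each reader directly around its target.

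Draw $m$ parallel tracks from the ports of the probes along the tube, using only the two middle edges of each slot. When the tracks reach $X_i$, track $i$ stops there. Each remaining track passes $X_i$ on the side on which it lies relative to track $i$. Finally, replace each core and each track by the required number of nested lassos around it and its target.

By Lemma~\ref{lem:tube}, the load on $\ell_j$ for $j\le b$ is $w_j\Lambda$ plus the left side of \eqref{eq:bits}. On any gate, the terms $y_j$ contribute at most $2w_hY$. A track crosses a gate at most $2^h$ times, so the probes contribute at most $(2^{h+1}+1)Y$. These two bounds sum to at most $E$. The remaining load is $\Lambda$ times the standard load on a fold gate. It is $P_i$ on the second edge of slot $i$ and $P_i'$ on the third. The first and fourth edges carry only their readers. So the family is feasible.

\medskip\noindent\emph{Necessity.}
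Apply Lemma~\ref{lem:doubling} to a routing. For each fold request choose its \emph{outermost} exact lasso. At least $\Lambda-\sigma$ lassos of that request are nested in it, counting itself. By Lemma~\ref{lem:doubling}(b) we may speak of the tube, cells, and layers defined by the chosen lassos. By Observation~\ref{obs:lasso}(a), the lassos and targets of all probes and readers lie in the tube. Let $X_i$ lie in cell $a_i$ of $\Delta_Q$. We claim that $a_i=2\xi_i$.

The fold requests leave at most $E$ units of capacity on each of $e_h$ and $e_{h+1}$. As $\Lambda>2E$, some lasso of upper reader $i$ stays in $\Delta_Q$. Its base is on the upper boundary, so the lasso and its target $U_i$ lie in cell $0$.

The second gate of slot $i$ joins $U_i$ to $X_i$ within $\Delta_Q$. Hence, for each of the top $a_i$ layers, it contains a segment that runs across that layer. This segment is a cross-cut of the inside of a chosen lasso, and it separates the base of that lasso from its target. By Observation~\ref{obs:lasso}(b), it carries at least $2(\Lambda-\sigma)$ crossings of fold lassos, counting its ends. Every lasso of the upper reader crosses the same gate. Therefore
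\[
(P_i-4\Lambda\xi_i)+2a_i(\Lambda-\sigma)\le P_i+E .
\]
This gives $(a_i-2\xi_i)\Lambda\le a_i\sigma+E/2<\Lambda$, so $a_i\le2\xi_i$. The same argument for the lower reader gives $w_h-a_i\le w_h-2\xi_i$. This proves the claim.

By Lemma~\ref{lem:tube}, there are $n_j(\xi_i)$ lanes of $\ell_j$ that separate the port of probe $i$ from $X_i$ in the tube. Each lasso of the probe crosses each of them at least twice. By Lemma~\ref{lem:doubling}(a), the fold requests cross $\ell_j$ at least $\sum_{t\le j}2^{j-t}(\Lambda+y_t)$ times. Comparing the total with $\cp(\ell_j)$ gives \eqref{eq:bits}.
\end{proof}

\section{Hardness for parameter $k$}\label{sec:hardness}

\subsection{Implementing variable demands}

\begin{definition}
A \emph{demand system} consists of integer variables with finite intervals as domains, linear equations with integer coefficients, and networks in which every request is \emph{labeled} by a variable. Distinct variables used as labels must have disjoint domains, consisting of integers at least $2$. A solution is an assignment that satisfies the equations and makes every network routable when each demand equals the value of its label.

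The \emph{length} of the system is the number of variables and requests plus the sum of the absolute values of all coefficients. Constant terms are not counted.
\end{definition}

\begin{proposition}\label{prop:bus}
A demand system of length $L$ with all domains in $[-D,D]$ can be transformed into an equivalent thread instance with $\Oh(L+\log D)$ threads and pins. The running time and the total capacity of the output are polynomial in $D$, the size of the system, and the total capacity of its networks.
\end{proposition}
\begin{proof}
\emph{Removing the equations.}
Shift the variables that are not labels so that all domains are disjoint and contained in $[2,D']$, where $D'=\Oh(LD)$. For each variable $x$, add a variable $\bar x$ with the mirrored domain and the equation $x+\bar x=2D'+1$. Use these variables to eliminate negative coefficients. Now there are $K=\Oh(L)$ variables $x_1,\dots,x_K$ with disjoint domains, numbered in increasing order. Every equation has the form $x_{v_1}+\dots+x_{v_t}=c$, with repetitions allowed.

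Choose the least $h\ge2$ with $W:=2w_h>2D'$, and put $N=W+K+2$. All values lie in $[2,N-1]$. We may assume $2t\le c\le t(N-1)$ in each equation, as otherwise there is no solution.

Call the given networks \emph{upper}. We also allow \emph{lower} networks, in which a request labeled $x$ has demand $N+1-x$. A \emph{$c$-bottleneck} has two vertices joined by an edge of capacity $2c$. It has $t$ ports at the first vertex, and its $t$ targets are bounded by loops of capacity $N$ placed side by side at the second. By Observation~\ref{obs:lasso}(b), demands in $[N]$ are routable there exactly when their sum is at most $c$. Replace each equation by an upper $c$-bottleneck and a lower $(t(N+1)-c)$-bottleneck, both labeled by $x_{v_1},\dots,x_{v_t}$. This leaves no equations and $R=\Oh(L)$ requests.

\medskip\noindent\emph{The graph.}
The \emph{bus} consists, from left to right, of an \emph{entry}, $3R$ blocks, and an \emph{exit}. Consecutive parts are joined by single edges $\kappa_0,\dots,\kappa_{3R}$, called \emph{links}. The entry and the exit each consist of two vertices joined by $K+1$ parallel edges. Each request owns three consecutive blocks: a digon (two vertices joined by two edges), a single vertex called its \emph{junction}, and another digon. All these edges have capacity $N$.

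Draw the upper networks above the bus and the lower networks below it. Join each junction to the port of its request by an edge of capacity $2N$, called a \emph{stalk}, and identify the port with the gate of the stalk. We order the blocks so that the requests of each network are consecutive and follow the order of its ports along its outer face. The result is a plane graph $Q$.

Take the fold of height $h$ around $Q$, attached at the two ends of the bus. Give every fold gate its standard load as capacity.

\medskip\noindent\emph{The threads.}
\begin{itemize}
\item For $j\in[h]$, a \emph{generator} starts and ends in $s_j$. It has one pin, at the end of $\ell_j$ on $F_j$. The pin is directed so that $F_j$ lies on the same side of the curve as its inside. Thus the curve must be a lasso.
\item The \emph{top guard} goes from the upper corner of the right vertex of the entry to the upper corner of the left vertex of the exit. It has rightward pins at the upper ends of $\kappa_0,\dots,\kappa_{3R}$, in this order. The \emph{bottom guard} is symmetric.
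\item The thread of $x_v$ starts at the right vertex of the entry, on the $v$-th bounded face of the entry from the top. It ends symmetrically at the exit. It has three pins for each request labeled $x_v$, taken from left to right. The first and third lie in the two digons of the request, at the lower end of the upper gate, directed rightwards. The second lies at the target's end of a gate provided by Definition~\ref{def:network}. It is directed so that the target is on the right in an upper network and on the left in a lower network.
\end{itemize}
There are $\Oh(h+K+R)=\Oh(L+\log D)$ threads and pins.

\medskip\noindent\emph{From an assignment to curves.}
Draw the generators as the standard lassos, which have $W$ arcs across $Q$. Together with the guards and the threads of the variables, these arcs form $N$ \emph{strands}, numbered from the top. Since $2\le x_1<\dots<x_K\le N-1$, we can distribute the $W$ arcs among the edges of the entry so that the thread of $x_v$ becomes strand number $x_v$. Do the same at the exit.

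Consider a request labeled $x_v$. In its digons, strands $1,\dots,x_v$ take the upper edge and the others take the lower edge. If its network is upper, strands $1,\dots,x_v$ go up the stalk, follow the $x_v$ lassos of a routing, and come back. If it is lower, strands $x_v,\dots,N$ do this. The other strands cross the junction directly. In both cases strand $x_v$ follows the innermost lasso. By Observation~\ref{obs:lasso}(a), that lasso makes the crossing nearest to the target on the pinned gate. So all pins are passed, and the family is feasible.

\medskip\noindent\emph{From curves to an assignment.}
By Lemma~\ref{lem:doubling} with $\Lambda=1$ and $E=0$, the generators have $W$ arcs across $Q$. These arcs and the other $K+2$ threads must all cross the bridges $\kappa_0$ and $\kappa_{3R}$, which have capacity $N$. So each crosses both exactly once. This gives $N$ disjoint strands across the disc between these two gates. Number them from the top. By their pins, the guards are strands $1$ and $N$. Let $x_v$ be the number of the strand belonging to the thread of $x_v$. We deal with the domains at the end.

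Every link gate meets both guards, so it meets all $N$ strands. By its capacity, it meets each exactly once. The parts of the link gates between the guards are disjoint cross-cuts of the region between the guards. Hence every strand crosses the links in the same order and direction as the top guard.

Suppose an arc in the room of a junction has both ends on the stalk. Push an innermost such arc across the stalk gate. This reduces the number of crossings and affects no pin, so we may assume that no such arc exists. A strand that enters a junction from its stalk must now leave through a link. Consequently, between the two links of a junction, a strand either crosses the room directly or makes a single trip into the network and returns through the same stalk.

Consider a request labeled $x_v$ in an upper network. Strand $x_v$ passes the pin at the target after the first digon of the request and before the second. So it makes a trip from this junction. In the room of the junction it goes from the left link to the stalk, and later from the stalk to the right link. Its trip therefore starts to the left of where it ends and has its inside on the right. By the pin, the trip is a lasso.

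The same two arcs in the junction force strands $1,\dots,x_v-1$ to make trips that start further left and end further right. These trips are nested around the first one, so they are lassos too. We obtain $x_v$ lassos. In a lower network we symmetrically obtain $N+1-x_v$ lassos. Trips from different junctions are disjoint, so every network is routable.

It remains to force each $x_v$ into its domain $[\alpha,\beta]$. To this end, before building the bus, we add an upper $\beta$-bottleneck and a lower $(N+1-\alpha)$-bottleneck, each with a single request labeled $x_v$. This adds only $2K$ requests.
\end{proof}

\subsection{From tables to demands}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Call a number \emph{small} if it is bounded by $(m2^w)^{\Oh(1)}$. By Proposition~\ref{prop:bus} and Lemma~\ref{lem:threads}, it suffices to construct an equivalent demand system of length $\Oh(m+w)$ with small domains and small total capacity. We discard unconstrained variables, so $\Oh(m+w)$ variables remain. Unless stated otherwise, the domain of a new variable runs from $0$ to a small upper bound on its intended value.

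We temporarily allow two more kinds of constraints.
\begin{itemize}
\item A \emph{convex constraint} is $\eta\ge\psi(\xi)$. Here $\xi$ has a domain $[0,D_0]$, on which $\psi$ is a nondecreasing convex function with small nonnegative integer values.
\item A \emph{bit constraint} is the family of equations $z_j=\sum_ig_i\,\xi_i[j]$ for $j\in[b]$. Here each $\xi_i$ has domain $[0,2^b-1]$. The variables $g_i$ are its \emph{weights}.
\end{itemize}
Two convex constraints express multiplication by a small positive constant $\alpha$. Indeed, $\eta=\alpha\xi$ is equivalent to $\eta\ge\alpha\xi$ and $\bar\eta\ge\alpha\bar\xi$, where $\xi+\bar\xi=D_0$ and $\eta+\bar\eta=\alpha D_0$. Multiplications by $2^w$, $2^{2w}$, and $\Lambda$ below are expressed in this way. All remaining coefficients are at most $4$ in absolute value.

\medskip\noindent\emph{Step 1: Removing the tables and the transposition.}
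Let $b=3w$. If table $i$ has variables $u,u',u''$, introduce $\xi_i=u+2^wu'+2^{2w}u''$. The table then says $\xi_i\in S_i$ for a set $S_i\subseteq[0,2^b-1]$. Put $o_i=(i+1)2^b$ and introduce the weight $g_i=o_i+\xi_i$ with domain $[o_i,o_i+2^b-1]$.

Add the bit constraint $z_j=\sum_{i=1}^mg_i\,\xi_i[j]$ and the equations $H_b=z_b$ and $H_j=z_j+2H_{j+1}$ for $j<b$. They give $H_1=\sum_i(o_i+\xi_i)\xi_i$. The function
\[
\psi_i(\xi)=(o_i+\xi)\,\xi+1_{[\xi\notin S_i]}
\]
is nondecreasing. It is convex, because the second differences of its two terms are $2$ and at least $-2$. Add the constraints $\eta_i\ge\psi_i(\xi_i)$ and $\sum_i\eta_i=H_1$. They can be satisfied exactly when $\xi_i\in S_i$ for all $i$.

For the transposition, use a second bit constraint $z'_j=\sum_{i=1}^w2^i\,r_i[j]$ for $j\in[w]$, whose weights have the singleton domains $\{2^i\}$. Add the equations $z'_j=2c_j$. All weights of both bit constraints have pairwise disjoint domains of integers at least $2$.

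\medskip\noindent\emph{Step 2: Removing the bit constraints.}
Consider a bit constraint with $b$ bits. Let $Z$ be $2^b$ times the sum of the largest values of its weights. Introduce $T_1,\dots,T_b$ with domain $[0,Z]$, and put $T_0=0$. We first enforce
\begin{equation}\label{eq:loads}
\sum_ig_i\,n_j(\xi_i)\le T_j\qquad(j\in[b]).
\end{equation}
Apply Proposition~\ref{prop:bits} with $h=b+1$ and
\[
Y=7hZ,\qquad B_j=7Z\sum_{t\le j}t\,2^{j-t},\qquad P_i=2i\cdot2^{h+2}\Lambda,\qquad P_i'=(2i+1)2^{h+2}\Lambda .
\]
Here $B_j\le2^hY\le E$. We take the least $\Lambda\ge2^{h+1}\sigma$ that exceeds all values of all weights and of all previously created labels.

Label the probes by the weights. Label the other requests by new variables, defined by equations to equal the demands in Proposition~\ref{prop:bits}, where
\[
y_j=7jZ+4T_{j-1}-2T_j\quad(j\le b),\qquad y_h=0 .
\]
The labels of the fold requests have the domains $\Lambda+7jZ+[-2Z,4Z]$ and $\{\Lambda\}$. In particular $y_j\in[0,Y]$. The labels of the readers have the domains $[P-2^{h+1}\Lambda,P]$ for $P\in\{P_i,P'_i\}$. These domains are disjoint from each other and from those of all weights and earlier labels. By telescoping, $\sum_{t\le j}2^{j-t}y_t=B_j-2T_j$. So \eqref{eq:bits} is exactly \eqref{eq:loads}.

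With a second gadget, enforce $\sum_ig_i\,n_j(\bar\xi_i)\le\bar T_j$, where $\bar\xi_i=2^b-1-\xi_i$. Add the equations
\[
\Gamma_1=\sum_ig_i,\qquad\Gamma_{j+1}=2\Gamma_j,\qquad T_j+\bar T_j=\Gamma_j .
\]
Since $n_j(\xi_i)+n_j(\bar\xi_i)=2^{j-1}$, these conditions hold exactly when both families of inequalities are equalities. The required values lie in $[0,Z]$.

Finally, $n_j(\xi)+\xi[j-1]=\xi[j]+2n_{j-1}(\xi)$, with $n_0(\xi)=\xi[0]=0$. Hence the equations $T_j+z_{j-1}=z_j+2T_{j-1}$ for $j\in[b]$, with $z_0=0$, say precisely that $z_j=\sum_ig_i\,\xi_i[j]$.

At most four bit gadgets are used, so all numbers stay small. The length and the number of convex constraints are $\Oh(m+w)$.

\medskip\noindent\emph{Step 3: Removing the convex constraints.}
Let $D$ be a small upper bound on all domains so far and on all values of the functions $\psi$. Put $\nu=D$. The slopes of each $\psi$ are nondecreasing integers in $[0,D]$. So on its domain
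\[
\psi(\xi)=\psi(0)+\sum_{r=1}^\nu(\xi-\alpha_r)^+
\]
for some $\alpha_r\in[0,D]$, where unused terms have $\alpha_r=D$. For the $t$-th convex constraint $\eta\ge\psi(\xi)$, apply Proposition~\ref{prop:convex} with $\omega=10(2t+1)D$ and $a_r=3\nu\omega+\alpha_r$. Label its requests by new variables
\[
x=2\nu\omega+\xi+2(\eta-\psi(0)),\qquad y=\nu\omega-2(\eta-\psi(0)),
\]
with domains $2\nu\omega+[-3D,3D]$ and $\nu\omega+[-3D,3D]$. Then $x+y=3\nu\omega+\xi$. The hypotheses of the proposition hold, and \eqref{eq:convex} becomes $\eta\ge\psi(\xi)$.

The centers of the new domains are $10\nu D$ times $4t+2$ and $2t+1$. These multipliers are all distinct, so the new domains are pairwise disjoint and lie above $D$. Each convex constraint adds $\Oh(1)$ to the length and a small amount to the total capacity. This is the required demand system, and it can be constructed in time $(m2^w)^{\Oh(1)}$.
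\end{proof}

\subsection{Proofs of the main theorems}

The next lemma uses a standard grouping of clauses and variables. Related encodings appear in~\cite{CFGKMPS,GHLM}.

\begin{lemma}\label{lem:sat}
A 3-CNF formula with $\mu$ clauses can be transformed in time $2^{\Oh(\sqrt\mu)}$ into an equivalent table system of width $w=10\lceil\sqrt\mu\rceil$. The system consists of a transposition and one unary table for each of its $2w$ variables.
\end{lemma}
\begin{proof}
Give each occurrence of a variable its own copy, and tie the copies together by a cycle of implications. There are now at most $3\mu$ variables, each in at most three clauses. Let $s=\lceil\sqrt\mu\rceil$. Greedily color the variables with seven colors so that variables sharing a clause get different colors. Split the color classes into at most $3s+7\le w$ groups of size at most $s$, called columns.

Two clauses conflict if they contain variables from a common column. A clause conflicts with fewer than $9s$ others. So we can greedily divide the clauses into $w$ conflict-free rows.

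Assign each occurrence to the cell given by the row of its clause and the column of its variable. Distinct occurrences get distinct cells. Let the bit in that cell be the value of the variable at this occurrence. The table of $r_i$ says that all clauses of row $i$ are satisfied. The table of $c_j$ says that occurrences of the same variable in column $j$ get the same value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Part (b) follows from Lemma~\ref{lem:sat} and Theorem~\ref{thm:reduction}.

For (a), encode the existence of a $q$-clique in an $n$-vertex graph by $q$ variables and $\binom q2$ binary tables, each listing the adjacent pairs of vertices. Use the width $w=\max(q^2,\lceil\log_2n\rceil)$. Theorem~\ref{thm:reduction} gives $\Oh(w)$ pairs in time $2^{\Oh(w)}$. The assumed algorithm would thus solve the W[1]-complete problem \textsc{Clique} in time $2^{\Oh(w)}\le2^{\Oh(q^2)}n^{\Oh(1)}$.
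\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Fix $\mu$, or fix $n$ and $q$, and consider the corresponding encoding above. In both cases there are at most $2w$ tables, each involving at most two variables. Only the contents of the tables depend on the instance.

Let $t=2^w$. Given $t$ instances, add a selector variable to every table, and let its value determine whose contents are used. The resulting system is satisfiable exactly when one of the instances is a yes-instance. Theorem~\ref{thm:reduction} turns it into an instance with $k\le Cw$ in time $2^{\Oh(w)}$, where $C$ is an absolute constant.

Put $\varepsilon=1/(2C)$ and suppose that a compression of size $\Oh(2^{\varepsilon k})$ exists. For large $w$ we get a map $f$, computable in time $2^{\Oh(w)}$, from $t$-tuples of instances to strings of length less than $t$. The string lies outside the target language exactly when the tuple consists of no-instances.

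We finish with the covering argument of Fortnow and Santhanam~\cite{FS}. Let $U$ be a nonempty set of no-instances. There are fewer than $2^t$ possible strings, so one of them is the image of at least $(|U|/2)^t$ tuples from $U^t$. At least half of the elements of $U$ appear in these tuples. Start with all no-instances, record such a string, remove the instances that appear, and repeat. An instance is described by $2^{\Oh(w)}$ bits, so we record only $2^{\Oh(w)}$ strings.

Now an instance is a no-instance if and only if it belongs to some tuple that $f$ maps to a recorded string. A nondeterministic circuit of size $2^{\Oh(w)}$ can guess the tuple and check this. For the two encodings we obtain (S) and (C), respectively.
\end{proof}

Theorem~\ref{thm:reduction} also implies the kernelization lower bounds of~\cite{WZ} under their original assumptions, including WK[1]-hardness. They are derived there from the following statement with $\Oh(u^7)$ in place of $\Oh(u^2)$.

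\begin{corollary}\label{cor:setcover}
\textsc{Set Cover} with a universe of size $u$ reduces in polynomial time to \textsc{Planar (Edge-)Disjoint Paths} with $\Oh(u^2)$ pairs.
\end{corollary}
\begin{proof}
We may assume that the budget $\ell$ is at most $u$ and that the family $\mathcal S$ satisfies $2\le|\mathcal S|\le2^u$. Take $w=\lceil\log_2|\mathcal S|\rceil$. Variables $x_1,\dots,x_\ell$ select sets, and a Boolean variable $y_{i,j}$ says whether the first $j$ sets cover element $i$. One table on $(y_{i,j-1},x_j,y_{i,j})$ enforces this for each $i,j$. Unary tables require $y_{i,0}=0$ and $y_{i,\ell}=1$. Apply Theorem~\ref{thm:reduction}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that $\Oh(k)$ disjoint paths in a planar graph of size $2^{\Oh(k)}$ can choose and verify $k^2$ bits. Several questions remain.

\begin{itemize}
\item Our hard instances have exponential size. What is the best running time when $n=k^{\Oh(1)}$? Schrijver's algorithm takes time $2^{\Oh(k\log k)}$ there.
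\item What is the optimal degree of a polynomial kernel for the parameter $k+\tw$?
\item Theorem~\ref{thm:kernel} concerns many-one compressions. Can Turing kernels of size $2^{o(k)}$ be excluded under a comparable assumption?
\item Our lower bounds carry over to planar digraphs, by replacing each edge with two opposite arcs. The algorithm of~\cite{CMPP} for that case is doubly exponential in a polynomial of $k$. Is the directed problem strictly harder?
\end{itemize}

\begin{thebibliography}{99}\small

\bibitem{AKKLST} I.~Adler, S.~G. Kolliopoulos, P.~K. Krause, D.~Lokshtanov, S.~Saurabh, and D.~M. Thilikos. Irrelevant vertices for the planar disjoint paths problem. \emph{J. Combin. Theory Ser. B} 122:815--843, 2017.

\bibitem{AK} I.~Adler and P.~K. Krause. A lower bound on the tree-width of graphs with irrelevant vertices. \emph{J. Combin. Theory Ser. B} 137, 2019. See also arXiv:1011.2136.

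\bibitem{COO} K.~Cho, E.~Oh, and S.~Oh. Parameterized algorithm for the disjoint path problem on planar graphs: Exponential in $k^2$ and linear in $n$. \emph{SODA}, 2023. arXiv:2211.03341.

\bibitem{COW} K.~Cho, E.~Oh, and S.~Wiederrecht. Linear-time FPT algorithm for surface disjoint paths via surface cutting. arXiv:2609.29324, 2026.

\bibitem{CFGKMPS} M.~Cygan, F.~V. Fomin, A.~Golovnev, A.~S. Kulikov, I.~Mihajlin, J.~Pachocki, and A.~Soca{\l}a. Tight lower bounds on graph embedding problems. \emph{J. ACM} 64(3), 2017.

\bibitem{CMPP} M.~Cygan, D.~Marx, M.~Pilipczuk, and M.~Pilipczuk. The planar directed $k$-vertex-disjoint paths problem is fixed-parameter tractable. \emph{FOCS}, 2013. arXiv:1304.4207.

\bibitem{FS} L.~Fortnow and R.~Santhanam. Infeasibility of instance compression and succinct PCPs for NP. \emph{J. Comput. Syst. Sci.} 77(1):91--106, 2011.

\bibitem{GHLM} L.~Gourv\`es, A.~Harutyunyan, M.~Lampis, and N.~Melissinos. Filling crosswords is very hard. arXiv:2109.11203, 2021.

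\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.} 63(4):512--530, 2001.

\bibitem{KvL} M.~R. Kramer and J.~van Leeuwen. The complexity of wire-routing and finding minimum area layouts for arbitrary VLSI circuits. \emph{Advances in Computing Research} 2:129--146, 1984.

\bibitem{LMPSZ} D.~Lokshtanov, P.~Misra, M.~Pilipczuk, S.~Saurabh, and M.~Zehavi. An exponential time parameterized algorithm for planar disjoint paths. \emph{STOC}, 2020. arXiv:2103.17041.

\bibitem{GM6} N.~Robertson and P.~D. Seymour. Graph minors. VI. Disjoint paths across a disc. \emph{J. Combin. Theory Ser. B} 41(1):115--138, 1986.

\bibitem{GM13} N.~Robertson and P.~D. Seymour. Graph minors. XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63(1):65--110, 1995.

\bibitem{Sch} A.~Schrijver. Finding $k$ disjoint paths in a directed planar graph. \emph{SIAM J. Comput.} 23(4):780--788, 1994.

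\bibitem{WZ} M.~W{\l}odarczyk and M.~Zehavi. Planar disjoint paths, treewidth, and kernels. \emph{FOCS}, 2023. arXiv:2307.06792.

\bibitem{MinSum} \emph{Algorithms for minimum-sum disjoint paths in undirected graphs.} arXiv:2612.20867, 2026.

\end{thebibliography}
\end{document}
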